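\documentclass[10pt,a4paper]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Res}{\mathrm{Res}_{F/\qq_p}}

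\begin{document}
\begin{abstract}
We determine the geometric \'etale fundamental group of basic Rapoport--Zink spaces, and of basic local Shimura varieties, of rank at least two. Suppose that $G$ and $J_b$ are isotropic modulo center, which is automatic outside inner type $A$. We prove that the fundamental group is an extension of the level group $K\cap G^{\der}(\qq_p)$ by a finite central cyclic group, and that it equals the level group when $G$ is quasi-split. In that case the Rapoport--Zink tower is the universal cover. The covers we treat may be wildly ramified and need not be equivariant. For example, the supersingular Siegel space of genus $g\ge 2$ has fundamental group $\mathrm{Sp}_{2g}(\zz_p)$ for every $p$.
\end{abstract}

\title{The fundamental group of a Rapoport--Zink space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
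Fix a prime $p$. Rapoport--Zink spaces were introduced in \cite{RZ96} as moduli spaces of $p$-divisible groups in a fixed isogeny class. Much later work aims to describe them by group theory alone. B\"ultel and Pappas \cite{BP20} do this with $(G,\mu)$-displays. Daniels \cite{Dan19} recasts their definition in terms of tensor functors on the representations of $G$, and identifies the result with the classical space in the unramified EL case. On the generic fiber, Scholze and Weinstein \cite{SW20} construct a tower $(\cM_K)_{K\subset G(\qq_p)}$ of rigid spaces for every local Shimura datum $(G,b,\mu)$.

The connected components of these spaces are known, by work of Chen \cite{Che14}, Gleason--Louren\c{c}o \cite{GL22} and Gleason--Lim--Xu \cite{GLX22}. The next invariant is the fundamental group. The tower gives a surjection from the geometric fundamental group of a component of $\cM_K$ onto $K\cap G^{\der}(\qq_p)$. To find the kernel is a local version of the congruence subgroup problem \cite{BMS67,Ser70}.

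In the two classical examples the kernel is enormous. The Lubin--Tate space is an open polydisc, which has infinitely many cyclic covers of degree $p$, and Drinfeld's half-space has many Kummer covers. Wild covers are abundant on most non-proper rigid spaces, and general finiteness theorems concern the tame fundamental group \cite{AHLS26}. The closest earlier results we know impose equivariance. Scholze and Weinstein show that $\GL_n(\qq_p)$-equivariant covers of the half-space are dominated by Drinfeld's tower \cite[\S 7.3]{SW13}, and Taylor \cite{Tay24} studies equivariant connections on it. Over finite fields, Orlik \cite{Orl07} computes the fundamental groups of period domains.

In this paper we show that in higher rank the kernel is finite, and often trivial. Let $(G,b,\mu)$ be a local Shimura datum with $b$ basic, and put $J=J_b$. The \emph{rank} of $\mu$ is the largest number of pairwise strongly orthogonal roots $\alpha$ with $\langle\alpha,\mu\rangle=1$. It is the rank of the associated Hermitian symmetric space. It is at least two exactly when the flag variety of $\mu$ is neither a point nor a projective space.

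\begin{ass}\label{ass}
We have $G^{\der}=\Res G_0$, where $F/\qq_p$ is finite and $G_0$ is absolutely almost simple and simply connected. The groups $G^{\der}$ and $J^{\der}$ are isotropic, and $\mu$ has rank at least two.
\end{ass}

The isotropy condition always holds unless $G_0$ is of inner type $A$. Let $C$ be a complete algebraically closed extension of $\breve\qq_p$, and let $M_K$ be a connected component of $\cM_K$ over $C$. We write $\pi_1$ for the profinite group classifying all finite \'etale covers, and $\mu(F)$ for the group of roots of unity in $F$.

\begin{thm}\label{thm-main}
Under Assumption \ref{ass}, for every compact open subgroup $K\subset G(\qq_p)$, the kernel of
\[
\pi_1(M_K)\twoheadrightarrow K\cap G^{\der}(\qq_p)
\]
is central and cyclic, of order dividing $\#\mu(F)$.
\end{thm}

\begin{thm}\label{thm-qs}
If in addition $G$ is quasi-split, then $\pi_1(M_K)=K\cap G^{\der}(\qq_p)$.
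\end{thm}

There is no condition on $p$ or on the ramification of $G$. For example, a component of the supersingular Siegel space of genus $g\ge2$ has fundamental group $\mathrm{Sp}_{2g}(\zz_p)$. For isoclinic $p$-divisible groups of height $n$ and dimension $d$, with $0<d<n$ and $\gcd(d,n)>1$, one gets $\SL_n(\zz_p)$. The theorems also apply to unitary groups of signature $(r,s)$ with $r,s\ge2$, to spin groups of signature $(n,2)$ with $n\ge3$, to Hilbert--Blumenthal spaces of even dimension, and to $E_6$ and $E_7$.

In \cite{Dan19} the representations of $G$ are used to build the space. Theorem \ref{thm-main} gives a converse: the analytic space alone determines the representations of $G^{\der}$.

\begin{cor}\label{cor-tannaka}
Under Assumption \ref{ass}, every $\zz_\ell$-local system on $M_K$ with $\ell\ne p$ has finite monodromy. The tower induces an equivalence of tensor categories
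\[
\mathbf{Rep}_{\qq_p}(G^{\der})\xrightarrow{\sim}\varinjlim_{Y}\mathbf{Loc}_{\zz_p}(Y)[1/p],
\]
where $Y$ runs through the pointed connected finite \'etale covers of $M_K$.
\end{cor}

Here is an outline of the proof. At infinite level the space is a $G(\qq_p)$-torsor over one period domain and a $J(\qq_p)$-torsor over another. Both domains contain complete rational curves. Let $T$ be the $J^{\der}(\qq_p)$-torsor over such a curve. It is not quasi-compact, but it is covered by the translates of finitely many pieces. In characteristic zero, a cover of bounded degree has bounded ramification on all these translates at once. We combine this with a Harnack inequality to show that $T$ behaves like a proper curve: sections of a cover over $T$ persist when $T$ moves in a family (Theorem \ref{thm-family}). This is the step that controls wild covers. It implies a Lefschetz theorem, which extends sections from $T$ to the whole space.

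When the rank is at least two, a pair of orthogonal roots gives a map from a product $S\times T$ to the tower, where $S$ is a $G^{\der}(\qq_p)$-torsor over a rational curve. Moving $T$ along $S$ shows that every cover is invariant under $G^{\der}(\qq_p)$. It then descends to a period domain, up to a central extension of this group. For quasi-split $G$ we rule out the extension by a Hilbert symbol computation on the Lubin--Tate tower.

Several ideas are borrowed. The product $S\times T$ is a $p$-adic form of the polydisc theorem, which underlies Mok's rigidity theorems \cite{Mok89}. Passing from centrality to a metaplectic computation follows \cite{BMS67}. Descending an equivariant cover to a simply connected period domain follows \cite[\S 7.3]{SW13}. The charts of Lemma \ref{lem-chart} adapt a construction of Kedlaya and Achinger \cite[\S 6.6]{Ach17}.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
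\item Analytic spaces are Berkovich spaces over $C$, and smooth spaces have no boundary. We also view them as diamonds. A \emph{cover} is a finite \'etale map. Covers satisfy descent along pro-\'etale torsors \cite[\S 9]{Sch17}.
\item Connected covers stay connected when $C$ is enlarged, so we may enlarge $C$ in proving the theorems. Except in \S\ref{sub-LT}, we assume $|C^\times|=\rr_{>0}$.
\item For a point $x$, let $d(x)$ be the transcendence degree of the residue field of $\mathcal H(x)$ over that of $C$. A point of a smooth $n$-dimensional space is \emph{generic} if $d(x)=n$. An open subset is \emph{large} if it contains all generic points.
\item $\dd^n(s)$ and $\dd^n[s]$ are the open and closed polydiscs of radius $s$, and $\dd^n=\dd^n(1)$.
\item If $\cT$ is a torsor under a locally profinite group over an analytic space, its topological space is $\varprojlim|\cT/H|$, taken over compact open subgroups $H$.
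\end{itemize}

\section{Preliminaries}
\subsection{Covers of polydiscs}
Let $A$ be smooth, and let $W\to\dd^n\times A$ be a cover which is split over $\{0\}\times A$. A union of sheets over $\{0\}\times A$ defines an idempotent $e$ in the formal completion of $\mathcal O_W$ along these sheets. We call it a \emph{formal idempotent}.

For $s<1$ and an affinoid $A_0\subset A$, write $\mathcal O_W$ over $\dd^n[s]\times A_0$ as a direct summand of a free module. The coordinates of $e$ are then power series $\sum a_Iw^I$ with $a_I\in\mathcal O(A_0)$, and we can speak of convergence of $e$. We will use two remarks.
\begin{enumerate}[(a)]
\item If $e$ converges on $\dd^n[s]$ over each point of the Shilov boundary of $A_0$, then it converges on $\dd^n[s]\times A_0$. Indeed, this finite set computes the norms of the $a_I$.
\item If $e$ converges on $\dd^n[s]$ over a point of $A$, it does so over a neighborhood. Indeed, an open and closed subset of a fiber of a proper map of locally compact spaces extends to a neighborhood of that fiber.
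\end{enumerate}

Let $C'$ be the completed algebraic closure of $C(v_1,\dots,v_n)$ for the Gauss norm. The \emph{generic line} through $a\in\dd^n(C)$ is the map $\dd_{C'}\to\dd^n$ given by $u\mapsto a+uv$.

\begin{lemma}\label{lem-line}
A connected cover of $\dd^n$ has connected pullback to a generic line.
\end{lemma}
\begin{proof}
Take $a=0$. An idempotent on the pullback selects a set of sheets over $0$, and so a formal idempotent on the original cover. A coordinate $\sum a_Iw^I$ of the latter restricts to $\sum_k(\sum_{|I|=k}a_Iv^I)u^k$. The inner sum has absolute value $\max_{|I|=k}|a_I|$. Hence the formal idempotent converges on $\dd^n$, and it is $0$ or $1$.
\end{proof}

The next lemma is where we need $C$ to have characteristic zero.

\begin{lemma}\label{lem-split}
For each $m$ there is a constant $c(m)>0$ with the following property. If $A$ is smooth and $W\to\dd^n\times A$ is a cover of degree at most $m$, then over $\dd^n(c(m))\times A$ the cover $W$ is the pullback of its restriction to $\{0\}\times A$.
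\end{lemma}
\begin{proof}
For $n=1$ and $A$ a point, this says that a cover of degree at most $m$ of the disc splits over a disc whose radius depends only on $m$ and $p$. That is a theorem of Dwork--Robba \cite{DR79} and L\"utkebohmert \cite{Lut93}; see \cite[Theorem 2.4.3]{Ram05} for arbitrary $C$. Lemma \ref{lem-line} gives the case of any $n$. For general $A$, pass to a cover of $A$ that splits the restriction to $\{0\}\times A$, and apply (a) to each sheet.
\end{proof}

\subsection{Charts and large open subsets}
\begin{lemma}\label{lem-chart}
Let $X\to\Delta$ be smooth of relative dimension $n$, and let $x\in X$ lie over $\eta$. Then $x$ has arbitrarily small open neighborhoods $V$ admitting a finite \'etale $\Delta$-morphism $V\to\dd^n\times A$, where $A$ is an open neighborhood of $\eta$.
\end{lemma}
\begin{proof}
Choose a small affinoid neighborhood $N$ of $x$ in the fiber $X_\eta$, with \'etale coordinates $t_i$ satisfying $|t_i|\le1$. Choose a Noether normalization $y\colon N\to\dd^n[1]$ over $\mathcal H(\eta)$. Since $x$ is an interior point, the residues of the $y_i(x)$ are algebraic over the residue field of $\mathcal H(\eta)$. Replacing $y_i$ by a monic polynomial in $y_i$, we may assume $|y_i(x)|<1$.

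Put $f_i=y_i^{p^k}+pt_i$. The map $f\colon N\to\dd^n[1]$ is finite, because its reduction is finite. It is \'etale for large $k$, because $p^{-1}df_i$ is then close to $dt_i$. After a small perturbation, $f$ is defined on a neighborhood of $N$ in $X$.

Choose $s$ with $|f(x)|<s<1$. The preimage of $\dd^n[s]$ in $N$ is compact and lies in the interior of $N$. So it has a neighborhood in $X$ which is proper and \'etale, hence finite \'etale, over a neighborhood of $\dd^n[s]\times\{\eta\}$. Restrict to $\dd^n(s)\times A$ for small $A$, and rescale.
\end{proof}

In particular, a smooth space has a basis of connected open subsets that are covers of $\dd^n$. We call these \emph{charts}.

\begin{lemma}\label{lem-large}
Let $U$ be a large open subset of a smooth space $X$. Let $X'\to X$ be, locally on $X$, a disjoint union of inverse limits of covers. Then every open and closed subset of $X'|_U$ extends uniquely to an open and closed subset of $X'$. In particular, $U$ is connected if $X$ is.
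\end{lemma}
\begin{proof}
The question is local. Over a connected base, the open and closed subsets of an inverse limit of covers correspond to the $\pi_1$-invariant open and closed subsets of a geometric fiber. So it suffices to show that a large open subset $U$ of a connected cover $W$ of $\dd^n$ is connected.

Let $U_1$ be a component of $U$, and choose $w\in U_1(C)$ with image $a\in\dd^n(C)$. The pullback of $W$ to the generic line through $a$ is a connected curve. Its points of type $2$ form a connected set with $w$ in its closure. Such a point has residual transcendence degree $n+1$ over $C$. Up to algebraic extension and completion, its field is generated by $u$ and the field of its image in $W$. So the image is generic, and hence lies in $U_1$.

It follows that $U_1$ contains all points above the Gauss point of radius $r$ centered at $a$. For any two centers these Gauss points agree when $r$ is close to $1$. Thus $U$ has only one component.
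\end{proof}

\begin{lemma}\label{lem-flag}
Let $\cF$ be a flag variety of $G_C$ of dimension $n$. Let $\Omega\subset\cF$ be an open subset containing every point $x$ with $d(x)\ge n-1$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item For every $f\colon\pp^1\to\cF$, the set $\Delta_f$ of $g\in G_C^{\mathrm{an}}$ such that $gf$ maps into $\Omega$ is a large open subset.
\item Every cover of $\Omega$ is split.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be smooth, and let $\mathrm{ev}\colon P\times\pp^1\to\cF$ be smooth at a point $y$ lying over a generic point of $P$. Then $d(y)\ge\dim P$, while the fibers of $\mathrm{ev}$ near $y$ have dimension $\dim P+1-n$. So $d(\mathrm{ev}(y))\ge n-1$, and $\mathrm{ev}(y)\in\Omega$. Since $\pp^1$ is proper, this proves (i).

For (ii), choose $x\in\Omega(C)$. Choose a unipotent group $U$ which fixes $x$ and acts simply transitively on an open Schubert cell $Ux'$. There is a map $f\colon\pp^1\to\cF$ with $f(0)=x$ and $f(\infty)=x'$, such that all summands of $f^*T_\cF$ have degree at least $2$ \cite[IV.3.9]{Kol96}. The space of maps with these values at $0$ and $\infty$ is smooth at $f$. Let $P_0$ be a small polydisc around $f$ in it. The evaluation map $U\times P_0\times\pp^1\to\cF$ is smooth away from $0\in\pp^1$, where it is constant with value $x$. So the curves contained in $\Omega$ form a large open subset $P^\circ\subset U\times P_0$.

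Let $Z$ be a cover of $\Omega$. Since $\pp^1$ is proper and simply connected, the pullback of $Z$ to $P^\circ\times\pp^1$ comes from $P^\circ$. It is split along $0$, hence along $\infty$. By Lemma \ref{lem-large}, $Z$ splits over $(\Omega\cap Ux')\times P_0$. So it splits over $\Omega\cap Ux'$, and by the same lemma over $\Omega$.
\end{proof}

\subsection{Local Shimura varieties}\label{sub-lsv}
From now on Assumption \ref{ass} is in force. The rank condition is not used before \S\ref{sec-kernel}. Put $G_1=G^{\der}(\qq_p)$ and $J_1=J^{\der}(\qq_p)$. These groups are perfect and have no proper subgroups of finite index \cite[\S 7.2]{PR94}. Their proper open subgroups are compact \cite{Pra82}. The group $H^2(G_1,\rr/\zz)$ of topological central extensions is dual to $\mu(F)$ \cite{PR84,Pra04}.

We recall some facts from \cite[Lectures 23--24]{SW20}. The diamond $\cM_\infty=\varprojlim\cM_K$ parametrizes modifications $\cE_1\dashrightarrow\cE_b$ of type $\mu$ of $G$-bundles on the Fargues--Fontaine curve, at the point $\infty$ given by $C$. The modifications of $\cE_b$ of the relevant type form a flag variety $\cF$, and those of $\cE_1$ form a flag variety $\cF^\vee$. Both have dimension $n=\langle2\rho,\mu\rangle$. The period maps
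\[
\pi\colon\cM_\infty\to\Omega\subset\cF,\qquad \pi^\vee\colon\cM_\infty\to\Omega^\vee\subset\cF^\vee
\]
are torsors under $G(\qq_p)$ and $J(\qq_p)$ over the open loci where the modified bundle is basic. Passing to the dual datum exchanges the two sides.

A basic datum with $G^{\mathrm{ad}}$ simple and $\mu$ non-central is Hodge--Newton irreducible. If $G^{\der}$ is also isotropic and simply connected, then $\pi_0(\cM_\infty)$ is a torsor under $G(\qq_p)/G_1$ \cite[\S 1.5]{GLX22}. The same holds for $J$. Fix a component $M$ of $\cM_\infty$. Then $M\to\Omega$ is a $G_1$-torsor and $M\to\Omega^\vee$ is a $J_1$-torsor. We have $M_K=M/K_1$, where $K_1=K\cap G_1$.

\begin{lemma}\label{lem-codim}
Both $\Omega$ and $\Omega^\vee$ satisfy the hypothesis of Lemma \ref{lem-flag}.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $\Omega$. Its complement is a union of Newton strata, indexed by non-basic classes $b'$ with trivial Kottwitz invariant. On the stratum of $b'$ we have $d(x)\le n-\langle2\rho,\nu_{b'}\rangle$, by \cite[\S 4.2, Proposition 4.2.23]{CS17} applied to $J$. So we must exclude $\langle2\rho,\nu_{b'}\rangle=1$.

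The class $b'$ contains an element of the affine Weyl group of length $\langle2\rho,\nu_{b'}\rangle$ (\cite[Theorem 3.7]{He14}, \cite[\S 5]{HR17}). Suppose this element is a simple reflection $s$. Frobenius permutes the components of the affine Dynkin diagram transitively. It is not transitive on the vertices, because $G^{\der}$ is isotropic. So the Frobenius orbit of $s$ generates a finite group. Then $\nu_{b'}=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-noreduction}
The pullback of $M\to\Omega$ along a non-constant map $\pp^1\to\Omega$ has no reduction to a proper open subgroup of $G_1$. The same holds for $\Omega^\vee$ and $J_1$.
\end{lemma}
\begin{proof}
A proper open subgroup is profinite, and a torsor over $\pp^1$ under a profinite group is trivial. So a reduction would give a lift $\pp^1\to M$. Completing the modification at $\infty$ gives a point of $G$ with values in $H^0(\pp^1,\mathbb B_{\dR})$, and this point determines both period maps. But $H^0(\pp^1,\widehat{\mathcal O})=C$, so $H^0(\pp^1,\mathbb B_{\dR})=B_{\dR}(C)$. Both period maps would therefore be constant.
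\end{proof}

\section{Uniform sections}
\subsection{Definition}
Throughout this section, $X$ is a smooth space with a continuous action of $J_1$, and $Z\to X$ is a cover of degree $m$. No action on $Z$ is given.

\begin{cons}\label{cons}
Near the diagonal, the first projection $X\times X\to X$ is locally a bundle of polydiscs. By Lemma \ref{lem-split}, the diagonal has an open neighborhood on which the two pullbacks of \emph{every} cover of degree $m$ are identified, by an isomorphism extending the identity. Such an isomorphism is unique on each polydisc. So, after shrinking the neighborhood independently of the cover, these isomorphisms agree between charts and satisfy the cocycle condition.

Let $X_0\subset X$ be compact. If $H\subset J_1$ is a small compact open subgroup, then $(x,hx)$ lies in this neighborhood for all $h\in H$ and all $x$ near $X_0$. We obtain an $H$-equivariant structure on $j^*Z$ near $HX_0$, \emph{for all $j\in J_1$ at once}. Two such systems of structures agree on an open subgroup that does not depend on $j$.
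\end{cons}

\begin{Def}
Let $T$ be a $J_1$-torsor over $\pp^1$, and let $\varphi\colon T\to X$ be equivariant. A section $\sigma$ of $\varphi^*Z$ is \emph{uniform} if every compact $T_0\subset T$ admits a compact open $H$ such that, for all $j\in J_1$, the section $j^*\sigma$ is $H$-invariant on $HT_0$.
\end{Def}

It is enough to check this on one relatively compact open subset of $T$ that maps onto $\pp^1$. Indeed, finitely many of its translates cover any given compact set.

\begin{lemma}\label{lem-unique}
Suppose $T$ is the pullback of $M$ along a non-constant map $\pp^1\to\Omega^\vee$. Then two uniform sections that agree at one point are equal.
\end{lemma}
\begin{proof}
Let $\Sigma\subset T$ be the open and closed set where they agree. Write $t\sim t'$ if for all $j\in J_1$ we have $jt\in\Sigma\Leftrightarrow jt'\in\Sigma$. Near a given point, all the sets $j^{-1}\Sigma$ are invariant under a single $H$. Since $T/H$ is locally connected, the equivalence classes are open.

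So $T/{\sim}$ is a discrete $J_1$-set. It is transitive because $\pp^1$ is connected. This gives a reduction of $T$ to an open subgroup. By Lemma \ref{lem-noreduction} there is only one class, so $\Sigma=T$.
\end{proof}

\subsection{A Harnack inequality}
Write $\eta_r\in\dd$ for the Gauss point of radius $r$. The point of the next lemma is that $\delta$ depends on the cover only through its degree.

\begin{lemma}\label{lem-harnack}
Fix $k\ge1$ and $\varepsilon,r_0\in(0,1)$. There is a $\delta>0$ with the following property. Let $A\to\dd$ be a cover of degree at most $k$, let $r\mapsto t_r\in A$ be a continuous lift of $r\mapsto\eta_r$ on a subinterval of $(0,r_0]$, and let $a\in\mathcal O(A)$ satisfy $|a|\le1$. Then
\[
|a(t_{r'})|\le|a(t_r)|^{1-\varepsilon}\qquad\text{whenever }|\log(r'/r)|\le\delta .
\]
\end{lemma}
\begin{proof}
We may assume the degree is $k$. Let $\psi_1(r),\dots,\psi_k(r)\ge0$ be the values of $-\log|a|$ on the geometric fiber over $\eta_r$. Let $c_0=1,c_1,\dots,c_k\in\mathcal O(\dd)$ be the coefficients of the characteristic polynomial of $a$. For $x>0$ put
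\[
N_r(x)=\sum_i\min(\psi_i(r),x)=\min_i\bigl(-\log|c_i(\eta_r)|+(k-i)x\bigr).
\]
This is a concave function of $\log r\in(-\infty,0)$ with values in $[0,kx]$. So for $r\le r_0$ it is Lipschitz in $\log r$ with constant $Lx$, where $L=k/|\log r_0|$.

Let $y=-\log|a(t_r)|$. The cases $y=0$ and $y=\infty$ are trivial. Put $\lambda=\varepsilon y/2k$. The interval $[(1-\varepsilon)y,y]$ contains an interval $[x-\lambda,x+\lambda]$ with no $\psi_i(r)$ in its interior. Consider
\[
D(r')=2N_{r'}(x)-N_{r'}(x-\lambda)-N_{r'}(x+\lambda)=\sum_i\max\bigl(0,\lambda-|\psi_i(r')-x|\bigr).
\]
We have $D(r)=0$, so $D(r')\le4Ly\,|\log(r'/r)|$. Choose $\delta<\varepsilon/8kL$. Then $D(r')<\lambda$ in the given range, so no $\psi_i(r')$ equals $x$. The continuous function $-\log|a(t_{r'})|$ equals $y>x$ at $r'=r$. It therefore stays above $x$, and $x>(1-\varepsilon)y$.
\end{proof}

\subsection{Uniform sections in families}
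\begin{thm}\label{thm-family}
Let $\Delta$ be smooth, and let $\pp^1\times\Delta\to\Omega^\vee$ be non-constant on every fiber over $\Delta$. Let $\cT$ be the pullback of $M$, and let $\varphi\colon\cT\to X$ be $J_1$-equivariant. Then there are a cover $E\to\Delta$ and a map $E\times_\Delta\cT\to\varphi^*Z$ which identify each geometric fiber of $E$ with the set of uniform sections over the corresponding fiber of $\cT$.
\end{thm}
\begin{proof}
Such an $E$ is unique, so we may work in a neighborhood $A$ of a point $\eta\in\Delta$.

\emph{Step 1: boxes.} A \emph{box} is an open subset $B\subset\cT|_A$, relatively compact in $\cT$ and stable under a compact open subgroup $H\subset J_1$, together with a finite \'etale $A$-morphism $B/H\to\dd\times A$. Let $w$ be the coordinate on $\dd$, and let $B(s)$ be the locus $|w|<s$.

Apply Lemma \ref{lem-chart} to the spaces $\cT/H$, and use the properness of $\pp^1$. After shrinking $A$, we find finitely many boxes $B_i$ and radii $s_0<s_1<1$ such that the translates $jB_i(s_0)$, for $j\in J_1$, cover $\cT|_A$.

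The action of $J_1$ is proper, so only finitely many sets $jB_{i'}$ meet a given $B_i$. In each overlap, the locus where both coordinates have absolute value at most $s_0$ is proper over $A$. Shrinking $A$ again, we can therefore cover each $B_i(s_0)\cap jB_{i'}(s_0)$ by finitely many boxes contained in $B_i(s_1)\cap jB_{i'}(s_1)$. We call these the \emph{small boxes}.

Finally we take $A$ to be a chart, with a finite \'etale map $A\to\dd^k$. Let $\tilde A$ be its universal pro-cover. We will prove the following claim.
\begin{center}
\emph{A uniform section $\sigma$ over a geometric point $a$ of $\tilde A$ extends to a section over $\cT\times_\Delta\tilde A$ that is uniform on every fiber.}
\end{center}

Choose $H$ so small that it stabilizes all the boxes, that Construction \ref{cons} applies on them, and that every $j^*\sigma$ is $H$-invariant on them. The restriction of $\varphi^*j^*Z$ to $B_i$ descends to $B_i/H$. This gives covers
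\[
W_{ij}\to\dd\times A
\]
whose degree is bounded independently of $i$ and $j$. Let $A_{ij}\to A$ be the Galois cover, of bounded degree, that splits $W_{ij}$ along $w=0$. The section $\sigma$ defines an idempotent on the fiber of $W_{ij}$ at $a$. This selects a union of sheets along $w=0$, and so a formal idempotent $e_{ij}$ over $A_{ij}$.

Call a point $t\in\tilde A$ \emph{good} if all $e_{ij}$ converge on $\dd$ over $t$ and together define a section over the fiber $\cT_t$. That section is then uniform. The point $a$ is good.

\emph{Step 2: gluing.} Let $I\subset\tilde A$ be a connected set containing a good point $t_0$. Suppose that all $e_{ij}$ converge on $\dd[s_1]$ over all points of $I$. We show that every point of $I$ is good.

By remark (b), each $e_{ij}$ defines an open and closed subset of $\varphi^*Z$ over $jB_i(s_1)|_I$. This subset is a section, as one checks along $w=0$. On a translate of a small box, two of these sections agree on an open and closed set, and they agree over $t_0$. At every finite level the small box is split along $\{0\}\times\tilde A$. So the sections agree along $w=0$ over all of $I$. Every component of a cover of $\dd$ meets $w=0$, so they agree on the whole small box over $I$.

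Thus, for $t\in I$, the sections on the $jB_i(s_0)$ glue to a section $\sigma_t$ over $\cT_t$. The section $j^*\sigma_t$ is $H$-invariant on $B_i(s_0)$. It is then $H$-invariant on all of $B_i$, again because every component meets $w=0$. So it defines an idempotent on $W_{ij}$ over the whole disc, with Taylor expansion $e_{ij}$. Hence $t$ is good.

\emph{Step 3: moving along a path.} Convergence can be checked after enlarging $C$, so we may assume that $a$ is a rational point lying over $0\in\dd^k$. Pull everything back to the generic line through $0$, which is a disc with coordinate $u$. Step 2 remains valid after these base changes. Consider a path in the pullback of $\tilde A$ that starts at $a$. Assume that its image in the disc is a finite succession of segments, all of whose points after the first are of type $2$. We show that all points of the path are good.

Apply Lemma \ref{lem-split} in the variable $u$. There is a $c>0$ such that all the $W_{ij}$, viewed as covers of the $(w,u)$-bidisc, are constant in $u$ for $|u|<c$. So all $e_{ij}$ converge on $\dd$ along an initial part of the path. This part is good by Step 2.

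The rest of the path is a finite succession of compact segments of points of type $2$, lying inside some disc $|u|<r<1$. Fix $s_2\in(s_1,1)$. By Lemma \ref{lem-split} there is a $c_1\in(0,s_1)$ such that all $e_{ij}$ converge on $\dd[c_1]\times A_{ij}$. Choose $\varepsilon>0$ with $s_2^{1-\varepsilon}c_1^{\varepsilon}>s_1$. Use Lemma \ref{lem-harnack}, on the disc $|u|<r$ and with suitable centers, to cut the path into finitely many pieces on which its inequality holds for all the $A_{ij}$. This is possible because their degrees are bounded.

Suppose that a piece contains a good point $t$. Let $\sum a_lw^l$ be a coordinate of some $e_{ij}$ over $|w|\le s_2$, $|u|\le r$. After scaling by a constant, we have
\[
|a_l|\,c_1^l\le1\ \text{ everywhere},\qquad |a_l(t)|\,s_2^l\le1 .
\]
For every $t'$ in the piece, Lemma \ref{lem-harnack} gives
\[
|a_l(t')|\,c_1^l\le(c_1/s_2)^{l(1-\varepsilon)} .
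\]
So $e_{ij}$ has radius of convergence at least $s_2^{1-\varepsilon}c_1^\varepsilon>s_1$ at $t'$. This holds for all $i$ and $j$, so the piece is good by Step 2. By induction the whole path is good.

\emph{Step 4: conclusion.} Fix $i$, $j$ and $r<1$. The pullback of $A_{ij}$ to the generic line is connected, by Lemma \ref{lem-line}. So each of its points over $\eta_r$ is joined to $a$ by a path of the kind used in Step 3. In each further cover this path has a finite non-empty set of lifts starting at $a$. Hence it lifts to the pullback of $\tilde A$, and $e_{ij}$ converges on $\dd$ at its endpoint.

These endpoints map onto the Shilov boundary of the preimage of $\dd^k[r]$ in $A_{ij}$. By remark (a), $e_{ij}$ converges on $\dd\times A_{ij}$. Step 2 with $I=\tilde A$ now proves the claim.

By the claim and Lemma \ref{lem-unique}, the sections over $\cT\times_\Delta\tilde A$ obtained in this way form a finite set. It maps bijectively onto the set of uniform sections over any geometric point. The group $\pi_1(A)$ acts on it, and the action is continuous because a section is determined by a single $e_{ij}$. This finite $\pi_1(A)$-set is the required cover $E$.
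\end{proof}

\subsection{A Lefschetz theorem}
\begin{prop}\label{prop-lefschetz}
Let $\varphi\colon M\to X$ be $J_1$-equivariant. Let $T$ be the pullback of $M$ along a non-constant map $f\colon\pp^1\to\Omega^\vee$. If $\varphi^*Z$ has a uniform section over $T$, then it has a section over $M$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem-flag} and \ref{lem-codim}, the set $\Delta=\Delta_f$ is large in $G_C^{\mathrm{an}}$, and hence connected. Apply Theorem \ref{thm-family} to the family of curves $gf$, for $g\in\Delta$. We get a cover $E\to\Delta$. Its fiber at $1$ is non-empty, so it has positive degree.

Let $q(g)=gf(0)$, and restrict to $0\in\pp^1$. By Lemma \ref{lem-unique}, the map
\[
E\times_\Delta q^*M|_\Delta\to q^*\varphi^*Z|_\Delta
\]
is injective. It is therefore an isomorphism onto an open and closed subset. By Lemma \ref{lem-large} this subset extends over $q^{-1}(\Omega^\vee)$. Since $q$ is a fiber bundle with connected fibers, the extension is the pullback of an open and closed subset $Z'\subset\varphi^*Z$.

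Over $\Delta$, the cover $q^*Z'$ of $q^*M$ descends to $E$. The graph of this descent datum is an open and closed subset of $q^*(Z'\times_{\Omega^\vee}Z')|_\Delta$. In the same way, it comes from an open and closed subset of $Z'\times_{\Omega^\vee}Z'$. The latter is again the graph of a descent datum, since the conditions can be checked over a dense open set. So $Z'$ descends to a non-empty cover of $\Omega^\vee$. That cover is split by Lemma \ref{lem-flag}(ii).
\end{proof}

\section{The congruence kernel}\label{sec-kernel}
\subsection{A product of two curves}
\begin{prop}\label{prop-product}
After enlarging $C$, there are non-constant maps $f\colon\pp^1\to\Omega$ and $f^\vee\colon\pp^1\to\Omega^\vee$ with the following property. Let $S$ and $T$ be the pullbacks of $M$ along $f$ and $f^\vee$. Then there are a $G_1\times J_1$-equivariant map
\[
\Phi\colon S\times T\to M
\]
and a point $s_0\in S(C)$ such that $\Phi(s_0,\cdot)$ is the natural map $T\to M$.
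\end{prop}
\begin{proof}
Let $\xi$ be a uniformizer of $B^+=B^+_{\dR}(C)$. A point $m\in M(C)$ identifies the completions of $\cE_1$ and $\cE_b$ at $\infty$ after inverting $\xi$. A \emph{frame} at $m$ is a trivialization of this common torsor in which the two completions become the points
\[
L=G(B^+),\qquad L^\vee=\xi^\mu G(B^+)
\]
of the $B^+_{\dR}$-Grassmannian. A frame identifies $\cF$ with the orbit of $L$ under the stabilizer of $L^\vee$. It identifies $\cF^\vee$ with the orbit of $L^\vee$ under the stabilizer of $L$.

Choose strongly orthogonal roots $\alpha,\beta$ with $\langle\alpha,\mu\rangle=\langle\beta,\mu\rangle=1$. The corresponding subgroups $G_\alpha,G_\beta\cong\SL_2$, defined over $\bar\qq_p\subset B^+$, commute. Let $\mathcal P_\alpha$ be the stabilizer of $L^\vee$ in the loop group of $G_\alpha$. Let $\mathcal P_\beta$ be the stabilizer of $L$ in the loop group of $G_\beta$. The orbits $\mathcal P_\alpha L$ and $\mathcal P_\beta L^\vee$ are projective lines
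\[
f\colon\pp^1\to\cF,\qquad f^\vee\colon\pp^1\to\cF^\vee,
\]
which we parametrize so that $f(0)=L$ and $f^\vee(0)=L^\vee$. For $g\in\mathcal P_\alpha$ and $h\in\mathcal P_\beta$ we have
\[
(gL,hL^\vee)=gh\cdot(L,L^\vee).
\]
So $f(y)$ and $f^\vee(z)$ are in relative position $\mu$ for all $(y,z)\in\pp^1\times\pp^1$.

By Beauville--Laszlo gluing we get modifications $\cE(y)\dashrightarrow\cE^\vee(z)$ of type $\mu$, in which the source depends only on $y$ and the target only on $z$. A point of $S$ over $y$ gives an isomorphism $\cE_1\cong\cE(y)$. A point of $T$ over $z$ gives an isomorphism $\cE^\vee(z)\cong\cE_b$. Composition defines an equivariant map $\Phi\colon S\times T\to\cM_\infty$, and $m$ gives the point $s_0$.

Suppose that $f$ and $f^\vee$ map into $\Omega$ and $\Omega^\vee$. The induced map from $S\times T$ to $\pi_0(\cM_\infty)$ then factors through the connected space $\pp^1\times\pp^1$. So $\Phi$ lands in $M$.

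It remains to choose $m$ and the frame so that both curves lie in the period domains. As these choices vary, $f=gf_0$ and $f^\vee=g^\vee f_0^\vee$, for fixed curves $f_0,f_0^\vee$ and elements $g,g^\vee\in G_C$. Let $P$ and $P^\vee$ be the stabilizers of $f_0(0)$ and $f_0^\vee(0)$. They are opposite parabolic subgroups. Changing the frame multiplies $(g,g^\vee)$ on the right by an arbitrary element of $R$, the fiber product of $P$ and $P^\vee$ over their common Levi quotient. The group $R$ surjects onto both $P$ and $P^\vee$.

The set $\Delta_{f_0^\vee}\cdot f_0^\vee(0)$ is non-empty and open in $\Omega^\vee$. Its preimage in $M$ has open image under $\pi$. So, over an extension of $C$, this preimage contains a point $m$ such that $\pi(m)$ is generic over the original field. At this $m$, the elements of $R$ for which $f^\vee$ maps into $\Omega^\vee$ form a non-empty open set. Choose a generic point of that set. The resulting $g$ is a generic point of the fiber of $G_C\to\cF$ over a generic point. So $g$ is generic, and it lies in $\Delta_{f_0}$ by Lemma \ref{lem-flag}(i).
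\end{proof}

\subsection{Every cover is Hecke invariant}
Let $Y\to M_K$ be a connected Galois cover with group $Q$, and let $Y_\infty$ be its pullback to $M$.

\begin{prop}\label{prop-invariant}
For every $g\in G_1$, the $Q$-torsors $g^*Y_\infty$ and $Y_\infty$ are isomorphic.
\end{prop}
\begin{proof}
The elements $g$ with this property form a subgroup $G_Y\subset G_1$. It is open, as it contains $K_1$. Put
\[
X=M_K\times M_K,\qquad Z=\underline{\mathrm{Isom}}_Q(\mathrm{pr}_1^*Y,\mathrm{pr}_2^*Y).
\]
Take $S$, $T$ and $\Phi$ as in Proposition \ref{prop-product}. Let $\Delta$ be the connected component of the smooth curve $S/K_1$ that contains the image of $s_0$. Apply Theorem \ref{thm-family} to the constant family $\cT=T\times\Delta$ and the map
\[
\varphi(t,s)=(\Phi(s_0,t),\Phi(s,t))\in X .
\]
Over $s_0$ the identity is a uniform section. Since $\Delta$ is connected, there is a uniform section over every point of $\Delta(C)$.

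Suppose that $g\in G_1$ and that $gs_0$ maps to $\Delta$. Over this point, $\varphi$ is the restriction to $T$ of the $J_1$-equivariant map $M\to X$ given by $m\mapsto(m,gm)$. Proposition \ref{prop-lefschetz} shows that $g\in G_Y$.

Suppose $G_Y\ne G_1$. Then $G_Y$ is compact, so $\Delta\to\pp^1$ has a finite fiber. Locally on $\pp^1$ this map is a disjoint union of covers. It is therefore a cover, and hence an isomorphism. This reduces $S$ to $K_1$, contradicting Lemma \ref{lem-noreduction}.
\end{proof}

\subsection{Centrality}\label{sub-central}
\begin{proof}[Proof of Theorem \ref{thm-main}]
Keep the notation above. Let $Y^0$ be a component of $Y_\infty$, and let $Q^0\subset Q$ be its Galois group over $M$. The kernel in the theorem is the inverse limit of the groups $Q^0$ as $Y$ varies, with surjective transition maps.

Let $\tilde G$ be the group of automorphisms of $Y^0$ that commute with $Q^0$ and lift an element of $G_1$. By Proposition \ref{prop-invariant}, the group of $Q$-equivariant lifts to $Y_\infty$ surjects onto $G_1$. The stabilizer of $Y^0$ has finite index in it, and $G_1$ has no proper subgroup of finite index. So we have a central extension
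\[
1\to Z(Q^0)\to\tilde G\to G_1\to1 .
\]
A small open subgroup of $K_1$ acts canonically on $Y^0$. Any two continuous lifts of the action of an open subgroup agree on a smaller open subgroup. So $\tilde G$ is a topological central extension, and it acts continuously.

The group $G_1$ acts on $Y^0/Z(Q^0)$. This connected cover of $M$ therefore descends to $\Omega$, and it is trivial by Lemma \ref{lem-flag}(ii). Hence $Q^0$ is abelian, and $Y^0\to\Omega$ is a $\tilde G$-torsor. The Galois group of $Y^0$ over $M_K$ is the preimage of $K_1$ in $\tilde G$, and $Q^0$ is central in it. This proves centrality.

Let $\chi$ be a character of $Q^0$ for which the pushout of $\tilde G$ is trivial in $H^2(G_1,\rr/\zz)$. Then $\chi$ extends to a continuous character of $\tilde G$. The extension has the same image as $\chi$, because $G_1$ is perfect. Its kernel gives an action of $G_1$ on $Y^0/\ker\chi$. As before this cover is trivial, so $\chi=1$. Thus the dual of $Q^0$ embeds in $H^2(G_1,\rr/\zz)$, which is cyclic of order $\#\mu(F)$.
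\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-tannaka}]
By Theorem \ref{thm-main}, small open subgroups of $\pi_1(M_K)$ map isomorphically onto pro-$p$ open subgroups of $G_1$. This gives the first assertion. The category on the right is that of germs at the identity of continuous $\qq_p$-representations of $G_1$, which is the category of representations of $\operatorname{Lie}G^{\der}$. Since $G^{\der}$ is semisimple and simply connected, this is $\mathbf{Rep}_{\qq_p}(G^{\der})$.
\end{proof}

\section{The quasi-split case}
The proof in \S\ref{sub-central} shows the following. If the kernel in Theorem \ref{thm-main} is non-trivial, then for some prime $\ell$ the torsor $M\to\Omega$ lifts to a non-split topological central extension of $G_1$ by $\zz/\ell$. We now exclude such a lift.

\subsection{The Lubin--Tate tower}\label{sub-LT}
Fix $n\ge2$ and an embedding $F\subset C$. Let $\mathcal L$ be a component of the infinite-level Lubin--Tate space of height $n$ over $F$. The Gross--Hopkins period map makes it an $\SL_n(F)$-torsor over $\pp^{n-1}$ \cite{GH94,SW13}.

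\begin{lemma}\label{lem-LT}
The restriction of $\mathcal L$ to a line in $\pp^{n-1}$ does not lift to any non-split topological central extension $\tilde G$ of $\SL_n(F)$ by $\zz/\ell$.
\end{lemma}
\begin{proof}
The obstruction to lifting $\mathcal L$ lies in $H^2(\pp^{n-1},\zz/\ell)$. This group does not change on restriction to a line, or on changing $C$. So we may suppose that $C=\mathbb C_p$ and that there is a lift $\mathcal N\to\mathcal L$ over all of $\pp^{n-1}$. It is unique up to isomorphism, because $\pp^{n-1}$ is simply connected.

Suppose first that $\ell\ne p$. Then $\tilde G$ splits over $\SL_n(\mathcal O_F)$ \cite{Moo68}. So $\mathcal N$ descends to the open polydisc $\mathcal L/\SL_n(\mathcal O_F)$, which has no cyclic covers of degree $\ell$. Hence $\mathcal N\to\mathcal L$ is split. The action of $\tilde G$ on the $\zz/\ell$-torsor $\pi_0(\mathcal N)$ then splits the extension, a contradiction.

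Now let $\ell=p$. By \cite{Moo68}, $F$ contains the $p$-th roots of unity, and $\tilde G$ is the restriction of the $p$-fold metaplectic cover of $\GL_n(F)$, for some identification of the centers. Let $E/F$ be unramified of degree $n$, and embed $E$ in the matrix algebra. For $e,u\in E^\times$ with $N_{E/F}(e)=1$, the commutator of their lifts to the metaplectic cover is the $p$-th power Hilbert symbol $(e,u)_E^{\pm1}$ \cite[Proposition 0.1.5]{KP84}.

Choose $e$ of norm one with $v_E(e-1)=1$. The extension $E(e^{1/p})/E$ is ramified, so there is a unit $u$ with $(e,u)_E\ne1$.

Let $D$ be the division algebra of invariant $1/n$ over $F$, and let $D^1$ be its norm one group. The Lubin--Tate formal $\mathcal O_E$-module gives a CM point $m$. We may assume $m\in\mathcal L$, with the embedding of $E$ as above. The point $m$ is fixed by $e_Ge_D$, where $e_G\in\SL_n(F)$ and $e_D\in D^1$ are the two images of $e$. By Lubin--Tate theory, $m$ is also fixed by $\gamma=(u,w)\in\GL_n(F)\times\mathrm{Gal}(\bar E/E^{\mathrm{nr}})$ for a suitable $w$. The automorphism $\gamma$ of $\mathcal L$ commutes with $e_G$ and with $D^1$.

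By the uniqueness of $\mathcal N$, the elements of $D^1$ lift to $\mathcal N$. So does $\gamma$, compatibly with conjugation by $u$ on $\tilde G$. The commutator $[x,\gamma]\in\zz/p$ of lifts is multiplicative in $x$. We compute it in three ways.
\begin{itemize}
\item $[e_G,\gamma]=(e,u)_E^{\pm1}$ is non-trivial.
\item $[e_D,\gamma]$ is trivial, because the abelianization of $D^1$ has order prime to $p$ \cite{Rie70}.
\item $[e_Ge_D,\gamma]$ is trivial, because both lifts act by translations on the $\zz/p$-torsor $\mathcal N_m$.
\end{itemize}
This is a contradiction.
\end{proof}

\subsection{Reduction to the Lubin--Tate tower}
\begin{proof}[Proof of Theorem \ref{thm-qs}]
We show that $M\to\Omega$ does not lift to a non-split central extension by $\zz/\ell$. The argument uses only that $b$ is basic, $\mu$ is non-central and $G_0$ is quasi-split.

Suppose first that $G_0=\SL_n$. The torsor $M\to\Omega$ depends only on the adjoint datum, as one sees by passing to the fiber product of two groups over their common adjoint group. So we may take $G=\Res\GL_n$. Then $\cF$ parametrizes subbundles $\cE\subset\cE_b$ on the Fargues--Fontaine curve of $F$ such that, at each point $\infty_\tau$ above $\infty$, the quotient is a $C$-vector space of given dimension $r_\tau$. Choose $\tau$ with $0<r_\tau<n$.

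Lower $r_\tau$ by one. The basic locus of the new flag variety is non-empty, so it contains a subbundle $\cE'\cong\mathcal O(1/n)$. The subbundles of $\cE'$ of colength one at $\infty_\tau$ form the Gross--Hopkins space $\pp^{n-1}$, and their trivializations form the Lubin--Tate space \cite{SW13}. Those that belong to $\cF$ form a linear subspace of dimension $n-r_\tau\ge1$. Lemma \ref{lem-LT} now gives the assertion.

Suppose next that $G_0$ is not $\SL_n$. The highest root defines an $F$-subgroup $G_\theta\cong\SL_2$ of $G_0$. Restriction from $H^2(G_0(F),\rr/\zz)$ to $H^2(G_\theta(F),\rr/\zz)$ is injective \cite{Moo68,Deo78}.

The centralizer of $G_\theta$ has rank one less than $G_0$. It is semisimple, except in outer type $A$, where it is a unitary group. So we can choose anisotropic maximal tori in $G_\theta$ and in its centralizer. They generate an anisotropic maximal torus of $G_0$. Let $T_0$ be the corresponding maximal torus of $G$, and put $H=T_0\cdot\Res G_\theta$.

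Some long root pairs non-trivially with $\mu$, and the Weyl group is transitive on the long roots of each simple factor. So $\mu$ has a conjugate $\mu_H\in X_*(T_0)$ which is non-central in $H$. The center of $H$ is anisotropic modulo that of $G$. Hence the basic class in $B(H,\mu_H)$ maps to $b$. This gives an equivariant map from the infinite-level space of $H$ to $\cM_\infty$. A lift of $M$ to a non-split extension would pull back to such a lift for $H$. This is impossible by the first case, with $n=2$.
\end{proof}

\subsection{Remarks on the hypotheses}
The rank condition cannot be dropped, even when $G$ and $J$ are both isotropic. For the unramified unitary group of signature $(1,2)$ and odd $p$, the reduced locus of the Rapoport--Zink space is a tree of Fermat curves of degree $p+1$ \cite{Vol10}. Its \'etale covers lift to the formal scheme. They give infinitely many independent cyclic covers of degree $\ell\ne p$ of the generic fiber.

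We do not treat non-basic $b$, nor the cases of inner type $A$ in which $G^{\der}$ or $J^{\der}$ is anisotropic. When $G$ is not quasi-split, we have not decided whether the finite kernel in Theorem \ref{thm-main} is trivial.

\begin{thebibliography}{AHLS26}
\bibitem[Ach17]{Ach17} P. Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017).
\bibitem[AHLS26]{AHLS26} P. Achinger, K. H\"ubner, M. Lara and J. Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601.
\bibitem[BMS67]{BMS67} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem[BP20]{BP20} O. B\"ultel and G. Pappas, \emph{$(G,\mu)$-displays and Rapoport--Zink spaces}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[Che14]{Che14} M. Chen, \emph{Composantes connexes g\'eom\'etriques de la tour des espaces de modules de groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
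\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Dan19]{Dan19} P. Daniels, \emph{A Tannakian framework for $G$-displays and Rapoport--Zink spaces}, arXiv preprint (2019).
\bibitem[Deo78]{Deo78} V. Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. 100 (1978).
\bibitem[DR79]{DR79} B. Dwork and P. Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256 (1979).
\bibitem[GH94]{GH94} B. Gross and M. Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
\bibitem[GL22]{GL22} I. Gleason and J. Louren\c{c}o, \emph{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.
\bibitem[GLX22]{GLX22} I. Gleason, D. G. Lim and Y. Xu, \emph{The connected components of affine Deligne--Lusztig varieties}, arXiv:2208.07195.
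\bibitem[He14]{He14} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
\bibitem[HR17]{HR17} X. He and M. Rapoport, \emph{Stratifications in the reduction of Shimura varieties}, Manuscripta Math. 152 (2017).
\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KP84]{KP84} D. Kazhdan and S. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[L\"ut93]{Lut93} W. L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. 111 (1993).
\bibitem[Mok89]{Mok89} N. Mok, \emph{Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific, 1989.
\bibitem[Moo68]{Moo68} C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).
\bibitem[Orl07]{Orl07} S. Orlik, \emph{The fundamental group of period domains over finite fields}, arXiv:0711.3728.
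\bibitem[PR84]{PR84} G. Prasad and M. S. Raghunathan, \emph{Topological central extensions of semi-simple groups over local fields I, II}, Ann. of Math. 119 (1984).
\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[Pra82]{Pra82} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).
\bibitem[Pra04]{Pra04} G. Prasad, \emph{Deligne's topological central extension is universal}, Adv. Math. 181 (2004).
\bibitem[Ram05]{Ram05} L. Ramero, \emph{Local monodromy in non-archimedean analytic geometry}, Publ. Math. IH\'ES 102 (2005).
\bibitem[Rie70]{Rie70} C. Riehm, \emph{The norm 1 group of a $\mathfrak p$-adic division algebra}, Amer. J. Math. 92 (1970).
\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
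\bibitem[Sch17]{Sch17} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Ser70]{Ser70} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970).
\bibitem[SW13]{SW13} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[SW20]{SW20} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.
\bibitem[Tay24]{Tay24} J. Taylor, \emph{Equivariant vector bundles with connection on Drinfeld symmetric spaces}, arXiv:2406.14543.
\bibitem[Vol10]{Vol10} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $GU(1,s)$}, Canad. J. Math. 62 (2010).
\end{thebibliography}
\end{document}
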